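\documentclass[a4paper]{amsart}
\usepackage{a4wide,amssymb,enumerate}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\SL}{\mathrm{SL}(2,\C)}
\DeclareMathOperator{\Tr}{tr}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title[On the largest domain of discontinuity]{On the largest domain of discontinuity in the character variety of a compact surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
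Let $\Sigma$ be a compact surface, orientable or not, which has Euler characteristic at most $-2$ or is a one-holed torus. We prove that the Bowditch set is the largest domain of discontinuity for the mapping class group in the $\SL$ character variety of $\Sigma$, and in each relative character variety. This set coincides with the set of simple-stable characters, and the action on its complement is conservative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we determine where the mapping class group $\MCG$ of a compact surface $\Sigma$ acts properly discontinuously on the character variety $\X=\mathrm{Hom}(\pi_1\Sigma,\SL)/\!/\SL$.

The convex-cocompact characters form the classical domain of discontinuity. For a free group $F_n$, Minsky \cite{Min} found a larger domain for the action of $\Out(F_n)$, the set $\X_{\mathrm{ps}}$ of primitive-stable characters, and asked whether it is maximal. For a surface group one can use simple closed curves in place of primitive elements. This gives the \emph{simple-stable} characters, which again form a domain of discontinuity; see Lee \cite{Lee}, Tholozan--Wang \cite{TW} and Schlich \cite{Sch}.

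A second approach, due to Bowditch \cite{Bow}, uses only traces. Let $\Sc_2$ be the set of essential $2$--sided simple closed curves in $\Sigma$. The \emph{Bowditch set} $\X_Q$ consists of the characters $\rho$ such that
\begin{enumerate}[(BQ1)]
\item $\Tr\rho(\gamma)\notin[-2,2]$ for every $\gamma\in\Sc_2$;
\item for every $K$, only finitely many $\gamma\in\Sc_2$ satisfy $|\Tr\rho(\gamma)|\le K$.
\end{enumerate}
It is known to be an open domain of discontinuity for three surfaces: the one-holed torus (Bowditch \cite{Bow}, Tan--Wong--Zhang \cite{TWZ}), the four-holed sphere (Maloni--Palesi--Tan \cite{MPT}) and the three-holed projective plane (Maloni--Palesi \cite{MP}). For the first two it is also known to equal the simple-stable set, by Lee--Xu \cite{LX}, Series \cite{Ser} and Schlich \cite{Sch}. See \cite{CMS} for a recent survey. These proofs depend on the combinatorics of curves in low complexity, and Maloni and Palesi \cite{MP} raise the problem of treating other surfaces.

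Less is known about maximality. For closed orientable surfaces, results of Souto--Storm \cite{SS} and Lee \cite{Lee} show that quasi-Fuchsian space cannot be enlarged across its boundary, but they do not exclude domains elsewhere in $\X$. Tholozan and Wang \cite{TW} ask whether the simple-stable set is maximal; see Minsky--Wang \cite{MW} for related work in rank one. To our knowledge, the largest domain of discontinuity in $\X$ has not been determined even for the one-holed torus.

\vskip 5pt

Throughout the paper, \emph{$\Sigma$ is a compact connected surface, orientable or not, with $b\ge 0$ boundary components, and either $\chi(\Sigma)\le-2$ or $\Sigma$ is a one-holed torus.} For $\omega\in\C^b$, let $\X_\omega\subset\X$ be the relative character variety with boundary traces $\omega$. The letter $V$ stands for $\X$ or for any $\X_\omega$. Our main result is the following.

\begin{introthm}\label{A}
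The set $\X_Q$ is open, and $\MCG$ acts on it properly discontinuously. Conversely, every neighborhood $U$ in $V$ of a point of $V\setminus\X_Q$ contains a character $\rho$ such that $\phi\rho\in U$ for infinitely many $\phi\in\MCG$.

Hence $\X_Q\cap V$ contains every open subset of $V$ on which $\MCG$, or a subgroup of finite index, acts properly discontinuously.
\end{introthm}

For the three-holed projective plane, this says that the domain constructed in \cite{MP} cannot be enlarged. For the one-holed torus, it says that $\X_{\mathrm{ps}}$ is the largest domain of discontinuity for $\Out(F_2)$, which answers Minsky's question in rank two. For closed surfaces it answers the question of Tholozan and Wang for the group $\SL$. The last two statements use the next theorem, in which $\ell_\rho$ is translation length in $\Hy^3$ and $\mathrm W$ is cyclically reduced word length.

\begin{introthm}\label{B}
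For a representation $\rho\colon\pi_1\Sigma\to\SL$, the following are equivalent:
\begin{enumerate}
\item $\rho$ satisfies {\rm(BQ1)} and {\rm(BQ2)};
\item there is $k>0$ such that $\ell_\rho(\gamma)\ge k\,\mathrm W(\gamma)$ for all $\gamma\in\Sc_2$;
\item $\rho$ is simple-stable.
\end{enumerate}
\end{introthm}

Maximality comes from a measure-theoretic statement, which identifies $\X_Q$ with the dissipative part of the action. Null sets refer to the Lebesgue measure class on the smooth part of $V$.

\begin{introthm}\label{C}
The action on $V\setminus\X_Q$ is conservative. That is, if $W\subset V\setminus\X_Q$ is measurable, then almost every $\rho\in W$ satisfies $\phi\rho\in W$ for infinitely many $\phi\in\MCG$.
\end{introthm}

The proof of Theorem \ref{B} replaces Bowditch's tree by pleated surfaces. By Bers' theorem a pleated surface carries curves of bounded length, and (BQ2) allows only finitely many such curves. This is the argument of Thurston \cite{Thu} and Bonahon \cite{Bon} for Kleinian surface groups, and the point is that it does not need discreteness. Pleated surfaces and Bers' constant have been used for non-discrete representations in \cite{GKW} and \cite{DT}, respectively.

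For Theorem \ref{C} we show that a typical character outside $\X_Q$ has infinitely many pants decompositions with bounded traces. We then count these decompositions on average, by unfolding in Fenchel--Nielsen coordinates as in Mirzakhani's work \cite{Mir}. For non-orientable surfaces the resulting integral diverges near $1$--sided curves of trace zero, just as the volume of moduli space does (Norbury \cite{Nor}). We avoid this by selecting special pants decompositions along a path of surfaces, which is built in the spirit of the interpolations of simplicial surfaces in \cite{Can}. Finally, Harnack's inequality passes from almost every point to every point. Normality of trace functions was used in a related way by Rebelo and Roeder \cite{RR}.

\vskip 5pt

Section \ref{s:not} contains the background. In Section \ref{s:BQ} we prove Theorem \ref{B} and the first sentence of Theorem \ref{A}. Section \ref{s:count} contains the count, and Section \ref{s:rec} completes the proofs. The invariant measure is constructed and computed in Appendix \ref{app}.

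\section{Notations}\label{s:not}

\subsection{Curves and the mapping class group}

Let $\Gamma=\pi_1\Sigma$. A simple closed curve is \emph{essential} if it bounds neither a disc nor a M\"obius band and is not homotopic to the boundary. We write $\Sc_1$ and $\Sc_2$ for the sets of homotopy classes of essential $1$--sided and $2$--sided curves, and $\Sc=\Sc_1\cup\Sc_2$.

A \emph{pants decomposition} is a maximal family $P\subset\Sc$ of disjoint curves. It cuts $\Sigma$ into $p=-\chi(\Sigma)$ pairs of pants, whose boundary curves we call \emph{cuffs}. A $2$--sided curve of $P$ gives two cuffs, and a $1$--sided curve $\alpha$ gives the single cuff $\alpha^2$. If $P$ has $e$ curves of the first kind and $s$ of the second, then $3p=2e+s+b$. Since $\Sigma$ is connected, we have:
\begin{equation}\label{adj}
\text{if $\chi(\Sigma)\le-2$, each pair of pants is glued to a \emph{different} one along a $2$--sided curve.}
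\end{equation}

The group $\MCG$ consists of the isotopy classes of homeomorphisms preserving each boundary component. It is finitely generated, it has finitely many orbits of curves and of pants decompositions, and Dehn twists about curves of $\Sc_2$ have infinite order \cite{FM,Kor,Stu}.

\begin{Lemma}\label{fill}
Let $Z$ be the complement in $\Sigma$ of regular neighborhoods of a possibly empty family of disjoint $1$--sided curves. There is a finite set $\mathcal C\subset\Sc_2$ of curves in $Z$ which is fixed elementwise by only finitely many mapping classes.
\end{Lemma}

\begin{proof}
After removing more M\"obius bands we may assume that $Z$ is orientable. Since $\chi(Z)=\chi(\Sigma)$, the surface $Z$ is not a pair of pants, so it is filled by two curves in minimal position. These belong to $\Sc_2$. They cut $\Sigma$ into discs, boundary collars and M\"obius bands. A mapping class fixing both curves has a representative preserving their union, and so induces an automorphism of this finite graph. If that automorphism is trivial, then the mapping class is trivial on each complementary piece. The stabilizer is therefore finite.
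\end{proof}

\subsection{Characters}

We write $G=\SL$ and use the same letter for a representation and its character. The action is $\phi\rho=\rho\circ\phi_*^{-1}$, and it preserves $\X_Q$ and each $\X_\omega$. If $\rho(\gamma)$ has eigenvalues $\mu^{\pm1}$ with $|\mu|\ge1$, then $\ell_\rho(\gamma)=2\log|\mu|$. Thus bounding the trace is equivalent to bounding $\ell_\rho$. Moreover $\ell_\rho(\gamma)$ is a positive harmonic function of the trace on $\C\setminus[-2,2]$, which is the set of traces of loxodromic elements.

Fix a hyperbolic metric $Y_0$ on $\Sigma$ with geodesic boundary. Its length function $\ell_0$ is comparable to $\mathrm W$.

\begin{Definition}
A representation $\rho$ is \emph{simple-stable} if there are a Lipschitz $\rho$--equivariant map $f_0\colon\widetilde Y_0\to\Hy^3$ and a constant $C$ such that
\[d(f_0(u),f_0(v))\ge C^{-1}d(u,v)-C\]
whenever $u$ and $v$ lie on the same lift of a closed geodesic of $\Sc_2$.
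\end{Definition}

The choices of $Y_0$ and $f_0$ do not matter. As in (BQ1) and (BQ2), no condition is imposed on $1$--sided curves.

\subsection{Hyperbolic surfaces}

Our hyperbolic surfaces have finite area and geodesic boundary, and may have cusps. We use two classical results \cite[Chapters 4 and 5]{Bus}, whose proofs do not require orientability.

\emph{The collar lemma.} A simple closed geodesic has an embedded collar whose width depends only on its length, and tends to infinity as the length tends to zero. Simple closed geodesics that do not meet the core avoid the collar. They also avoid the cusp neighborhoods bounded by horocycles of length $1$.

\emph{Bers' theorem.} For every $A$ there is $L\ge A$ with the following property. A hyperbolic surface of Euler characteristic $\chi(\Sigma)$ with boundary lengths at most $A$ has a pants decomposition by geodesics of length at most $L$. It can be chosen to contain any given simple closed geodesic of length at most $A$.

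Let $\alpha$ be a $1$--sided curve of a pants decomposition. Together with the adjacent pair of pants it forms a two-holed projective plane. This contains one other $1$--sided curve $\alpha^*$, and with suitable base points and orientations the other two cuffs are $\alpha\alpha^*$ and $\alpha(\alpha^*)^{-1}$. If $x,y$ are the traces of these cuffs, then
\begin{equation}\label{dual}
x+y=\Tr\rho(\alpha)\,\Tr\rho(\alpha^*).
\end{equation}
If $l_1,l_2$ are their lengths on a hyperbolic surface $Y$, the same identity reads \cite{Nor}
\begin{equation}\label{dual2}
\cosh(l_1/2)+\cosh(l_2/2)=2\sinh(\ell_Y(\alpha)/2)\sinh(\ell_Y(\alpha^*)/2).
\end{equation}

\section{Analysis of Bowditch representations}\label{s:BQ}

In this section we realize each curve of $\Sc_2$ on a pleated surface, and show that the BQ-conditions prevent these surfaces from degenerating along the realized curve.

\subsection{Pairs of pants}

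The first lemma extends the non-vanishing condition (BQ3) of \cite{MP}.

\begin{Lemma}\label{irr}
If $\rho\in\X_Q$, then $\rho$ is irreducible on every pair of pants $Q$ of every pants decomposition.
\end{Lemma}

\begin{proof}
Suppose that $\rho(\pi_1Q)$ is reducible, and assume first that $\chi(\Sigma)\le-2$. By \eqref{adj}, $Q$ is glued to another pair of pants $Q'$ along a curve $c$. In the four-holed sphere $Q\cup_cQ'$ there is a simple curve $uv$ crossing $c$ twice, with $u\in\pi_1Q$ and $v\in\pi_1Q'$. Twisting it about $c$ gives pairwise distinct curves $c^{-n}uc^nv\in\Sc_2$. By (BQ1), we can conjugate $\rho$ so that $\rho(c)$ is diagonal and $\rho(u)$ is upper triangular. Then $\rho(c^{-n}uc^n)$ is bounded as $n\to+\infty$ or as $n\to-\infty$. This contradicts (BQ2).

For the one-holed torus, write $\Gamma=\langle c,u\rangle$ and $\pi_1Q=\langle c,ucu^{-1}\rangle$, with $\rho(c)$ diagonal. Reducibility means that some entry of $\rho(u)$ vanishes. If it is a diagonal entry, then $\Tr\rho(c^nu)$ is bounded as $n\to+\infty$ or as $n\to-\infty$. Otherwise $\rho$ is reducible, and $\ell_\rho$ is the absolute value of a linear form on $H_1(\Sigma)=\Z^2$. Such a form is bounded on infinitely many primitive vectors. Both cases contradict (BQ2).
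\end{proof}

\subsection{Pleated surfaces}

We recall Thurston's construction \cite{Thu}, in the form that we need.

\begin{Lemma}\label{pleat}
Let $\rho\in\X_Q$ and $\gamma\in\Sc_2$. There are a hyperbolic surface $Y$ and a $1$--Lipschitz map $f\colon\widetilde Y\to\Hy^3$, equivariant for $\rho|_{\pi_1Y}$, such that:
\begin{enumerate}
\item $Y$ is obtained from $\Sigma$ by deleting the non-loxodromic boundary components and some $1$--sided curves that are disjoint from each other and from $\gamma$; the deleted curves become cusps;
\item each remaining boundary component $\delta$ has length $\ell_\rho(\delta)$;
\item $f$ maps each lift of the geodesic $\gamma$ isometrically onto a geodesic of $\Hy^3$.
\end{enumerate}
In particular $\ell_\rho\le\ell_Y$ on $\pi_1Y$.
\end{Lemma}

\begin{proof}
Extend $\gamma$ to a pants decomposition $P$. Divide each pair of pants into two ideal triangles, each having one vertex at each cuff. Choose equivariantly a fixed point in $\partial\Hy^3$ for each lift of a cuff. The stabilizers of any two vertices of a lifted triangle generate the group of the pair of pants. By Lemma \ref{irr}, the three corresponding fixed points are therefore distinct. Map each lifted triangle to the ideal triangle that they span, and pull back the metric.

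Consider a cuff $g$, and place its chosen fixed point at $\infty$ in the upper half-space. The adjacent triangles are vertical, and $\rho(g)$ multiplies heights by $e^{\pm\ell_\rho(g)}$. If $\ell_\rho(g)=0$, this end of the pair of pants is a cusp. Otherwise its completion has a geodesic boundary of length $\ell_\rho(g)$. The edges of the triangles accumulate on this boundary, and the map extends to an isometry from its lift onto the axis of $\rho(g)$.

Every $2$--sided curve of $P$ is loxodromic by (BQ1). Its two sides map isometrically onto the same axis, and we glue them by the isometry that makes the maps agree. If $\alpha\in P$ is $1$--sided and loxodromic, then $\rho(\alpha)$ translates its axis by half the length of the cuff $\alpha^2$, and we glue this cuff to itself antipodally. The other $1$--sided curves remain cusps. The resulting map is equivariant, and it is $1$--Lipschitz because it is so on each piece.
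\end{proof}

\subsection{Characterization of the Bowditch set}

\begin{proof}[Proof of Theorem \ref{B}]
Applying the definition of simple-stability to high powers of $\gamma$ gives $\ell_\rho(\gamma)\ge\ell_0(\gamma)/C$. So (3) implies (2), and (2) clearly implies (1).

Assume (1) and suppose that (3) fails. Fix $f_0$, and choose $\gamma_n\in\Sc_2$ such that the inequality defining simple-stability fails for $\gamma_n$ with $C=n$. Let $(Y_n,f_n)$ be given by Lemma \ref{pleat} for $\gamma_n$. We pass to subsequences freely.

\vskip 3pt
\underline{\textit{Step 1}:} the thick parts converge.

The boundary lengths of $Y_n$ do not depend on $n$. By Bers' theorem, $\Sigma$ has pants decompositions $P_n$ of bounded $Y_n$--length, where the deleted $1$--sided curves are included with length zero. The $2$--sided curves of $P_n$ have length at least $\min_{\Sc_2}\ell_\rho$, which is positive by (BQ1) and (BQ2). We may assume that $P_n=\phi_n(P)$ for a fixed $P$ and that all these lengths converge. After composing $\phi_n$ with Dehn twists, we may assume that the twist parameters converge too.

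Let $\alpha_1,\dots,\alpha_r\in P$ be the curves with limiting length zero. They are $1$--sided. Let $Z\subset Y_0$ be the complement of regular neighborhoods of the $\alpha_i$ and of the non-loxodromic boundary components. Let $Z_n\subset Y_n$ be the complement of the corresponding collars and cusp neighborhoods, chosen with boundary length $1$. Since the Fenchel--Nielsen coordinates converge, $\phi_n$ can be chosen to restrict to uniformly bi-Lipschitz homeomorphisms $Z\to Z_n$.

Take $\mathcal C$ in $Z$ as in Lemma \ref{fill}. The curves of $\phi_n(\mathcal C)$ have bounded $Y_n$--length, and hence bounded $\ell_\rho$. By (BQ2) and Lemma \ref{fill}, the $\phi_n$ represent finitely many mapping classes. After changing $P$, we may assume that they are all isotopic to the identity.

Let $\widetilde Z$ be a lift of $Z$, with stabilizer $H<\Gamma$. The maps $h_n=f_n\circ\widetilde\phi_n\colon\widetilde Z\to\Hy^3$ are uniformly Lipschitz and $\rho|_H$--equivariant. So, for $u\in\widetilde Z$, the generators of $\rho(H)$ move $h_n(u)$ a bounded distance. If $h_n(u)$ were unbounded, it would accumulate at a point of $\partial\Hy^3$ fixed by $\rho(H)$, contradicting Lemma \ref{irr}. Since $Z$ is compact, we conclude that
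\begin{equation}\label{close}
\sup_n\ \sup_{\widetilde Z}\ d(h_n,f_0)<\infty.
\end{equation}

\vskip 3pt
\underline{\textit{Step 2}:} for large $n$, the geodesic $\gamma_n$ lies in $Z_n$.

Otherwise, by the collar lemma, we may assume that every $\gamma_n$ crosses the same $\alpha=\alpha_i$, which is then a closed geodesic of $Y_n$ with length $l_n\to0$. Represent $\alpha$ by an element of $\Gamma$ whose square stabilizes a boundary line of $\widetilde Z$. In the upper half-plane, write $\alpha$ as the glide reflection $z\mapsto-e^{l_n}\bar z$. Let $\widetilde\gamma_n$ be a lift crossing its axis, with endpoints $-\sigma<0<\tau$. Since $\gamma_n$ is simple, $\widetilde\gamma_n$ does not cross its image under $\alpha$, which has endpoints $-e^{l_n}\tau$ and $e^{l_n}\sigma$. This forces $|\log(\sigma/\tau)|\le l_n$. Hence the projection of $\widetilde\gamma_n$ to the axis has length at most $l_n$.

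Let $u_n$ and $v_n$ be the points where $\widetilde\gamma_n$ meets the two sides of the lifted collar, with $u_n\in\widetilde\phi_n(\widetilde Z)$. The points $v_n$ and $\alpha u_n$ lie on the same side, and their projections are at most $2l_n$ apart. As the collar has boundary length $1$, we get $d(v_n,\alpha u_n)\le1$. The map $f_n$ is isometric on $\widetilde\gamma_n$, so
\[d(u_n,v_n)=d(f_n(u_n),f_n(v_n))\le d(f_n(u_n),\rho(\alpha)f_n(u_n))+1.\]
After translating by a power of $\alpha^2$, the point $\widetilde\phi_n^{-1}(u_n)$ lies in a fixed compact set. The right-hand side is then bounded, by \eqref{close}. But $d(u_n,v_n)$ is at least the width of the collar, which tends to infinity. This is a contradiction.

\vskip 3pt
\underline{\textit{Step 3}:} conclusion.

Parametrize $\gamma_n$ by arc length in $Y_n$, and lift $\phi_n^{-1}(\gamma_n)$ to a line $\lambda_n\colon\R\to\widetilde Z$. These lines are uniformly Lipschitz. By \eqref{close}, $f_0\circ\lambda_n$ is uniformly close to the unit speed geodesic $h_n\circ\lambda_n$. Since $f_0$ is Lipschitz, $\lambda_n$ is a uniform quasi-geodesic in $\widetilde Y_0$. By the Morse lemma it is uniformly close to a lift of the $Y_0$--geodesic $\gamma_n$. So $f_0$ is a uniform quasi-isometric embedding on these lifts, contrary to the choice of $\gamma_n$.
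\end{proof}

\subsection{Openness and proper discontinuity}

The next argument is Minsky's \cite{Min}.

\begin{Proposition}\label{open}
The set $\X_Q$ is open, and $\MCG$ acts on it properly discontinuously.
\end{Proposition}

\begin{proof}
Let $\rho\in\X_Q$. It is irreducible, so nearby characters come from nearby representations $\rho'$. Choose uniformly Lipschitz equivariant maps $f_{\rho'}$ depending continuously on $\rho'$. Every geodesic segment of a given length $R$ can be translated into a fixed compact subset of $\widetilde Y_0$. So, by Theorem \ref{B}, for $\rho'$ close enough to $\rho$ the map $f_{\rho'}$ sends the lifts of the geodesics of $\Sc_2$ to $R$--local quasi-geodesics, with constants independent of $R$. For large $R$ these are global quasi-geodesics with uniform constants \cite[Chapter 3]{CDP}. This proves openness.

It also shows that on a compact set $\mathcal K\subset\X_Q$ we have $C^{-1}\ell_0\le\ell_\rho\le C\ell_0$ on $\Sc_2$, for a single $C$. If $\phi\mathcal K$ meets $\mathcal K$, then $\ell_0(\phi\gamma)\le C^2\ell_0(\gamma)$ for all $\gamma\in\Sc_2$. By Lemma \ref{fill}, only finitely many $\phi$ satisfy this.
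\end{proof}

\section{Counting pants decompositions}\label{s:count}

In this section we show that, on a set without recurrence, almost every character has few pants decompositions with bounded traces. We call $V$ \emph{exceptional} if $\Sigma$ is the one-holed torus and $V=\X_2$, which is the variety of reducible characters. We assume here that $V$ is not exceptional.

\subsection{The invariant measure}

Given a pants decomposition $P$, let $t_P\colon V\to\C^d$ record the traces $x_c$ of its $2$--sided curves $c$, the traces $a_\alpha$ of its $1$--sided curves $\alpha$ and, when $V=\X$, the boundary traces $\omega_i$. Let $V_P\subset V$ be the set where no $x_c$ equals $\pm2$ and all the pairs of pants are irreducible. We write $|dx|^2$ for Lebesgue measure in a complex variable $x$. The following is proved in Appendix \ref{app}.

\begin{Proposition}\label{vol}
The variety $V$ is irreducible, and it carries an $\MCG$--invariant measure $\nu$ in the Lebesgue class. For every $P$ the following hold.
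\begin{enumerate}
\item The set $V_P$ is smooth, Zariski open and dense, and $t_P$ is a submersion on it.
\item Each fiber of $t_P|_{V_P}$ is a finite quotient of a torus $(\C^*)^e$, with coordinates $z_c$. The Dehn twist about $c$ multiplies $z_c$ by an eigenvalue of $\rho(c)$ and fixes the other coordinates.
\item On $V_P$, up to a constant factor,
\[d\nu=\prod_c\frac{|dx_c|^2}{|x_c^2-4|}\,\frac{|dz_c|^2}{|z_c|^2}\ \prod_\alpha\frac{|da_\alpha|^2}{|a_\alpha|^2}\ \prod_i|d\omega_i|^2,\]
where the last product is omitted if $V=\X_\omega$.
\end{enumerate}
\end{Proposition}

In particular, the trace of each curve of $\Sc$ is non-constant on $V$. So almost every character sends every curve of $\Sc$ to a loxodromic element and belongs to every $V_P$.

\subsection{Good pants decompositions}

The density of $\nu$ is not integrable near $a_\alpha=0$. The following definition is designed to compensate for this.

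\begin{Definition}
Let $K\ge1$. A pants decomposition $P$ is \emph{$K$--good} for $\rho$ if all the coordinates of $t_P(\rho)$ have modulus at most $K$, and one of the following holds:
\begin{enumerate}[(i)]
\item $|a_\alpha|\ge1/K$ for every $1$--sided $\alpha\in P$;
\item some $1$--sided $\alpha\in P$ minimizing $|a_\alpha|$ satisfies $|x+y|\le K|a_\alpha|$, where $x,y$ are the traces of the other two cuffs of the pair of pants adjacent to $\alpha$.
\end{enumerate}
\end{Definition}

If $\Sigma$ is orientable, then (i) holds automatically.

\begin{Lemma}\label{finite}
For all $P$ and $K$ there is a set $E\subset V$ with $\nu(E)<\infty$ such that almost every character for which $P$ is $K$--good can be moved into $E$ by Dehn twists about curves of $P$.
\end{Lemma}

\begin{proof}
Being $K$--good is a condition on $t_P(\rho)$, and so defines a set $B\subset\C^d$. Choose an origin measurably in each fiber. Let $E$ be the set of points of $V_P$ over $B$ with $1\le|z_c|\le K+1$ for all $c$. The eigenvalues of $\rho(c)$ have modulus at most $K+1$, and almost everywhere their modulus is not $1$. So Dehn twists move almost every point over $B$ into $E$. The fibers of $E$ have bounded volume, and it remains to show that
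\[\int_B\ \prod_c\frac{|dx_c|^2}{|x_c^2-4|}\prod_\alpha\frac{|da_\alpha|^2}{|a_\alpha|^2}\prod_i|d\omega_i|^2<\infty.\]

We have $4/|x^2-4|\le|x-2|^{-1}+|x+2|^{-1}$. Hence the integral of $|dx|^2/|x^2-4|$ over any disc of radius $R$ is at most $\pi R$. This settles the part of $B$ where (i) holds.

Consider the part where (ii) holds for a given $\alpha$, and put $r=|a_\alpha|$. Here $\chi(\Sigma)\le-2$. By \eqref{adj} we may assume that $x$ is one of the coordinates $x_c$, and that $y$ is determined by the other coordinates. Then $x$ ranges in a disc of radius $Kr$, which contributes at most $\pi Kr$. Each of the other $s-1$ curves $\alpha'\in P\cap\Sc_1$ satisfies $r\le|a_{\alpha'}|\le K$, and contributes at most $2\pi\log(K/r)$. The integral is thus bounded by a constant times
\[\int_0^K r\,\big(\log(K/r)\big)^{s-1}\,\frac{dr}{r}<\infty.\qedhere\]
\end{proof}

We say that a measurable set $W\subset V$ has \emph{multiplicity at most $n$} if, for every $\rho\in V$, at most $n$ elements $\phi\in\MCG$ satisfy $\phi\rho\in W$. For such a set and any measurable $E$, invariance of $\nu$ gives
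\begin{equation}\label{unfold}
\int_W\#\{\phi\mid\phi\rho\in E\}\,d\nu(\rho)=\sum_\phi\nu(\phi W\cap E)\le n\,\nu(E).
\end{equation}

\begin{Proposition}\label{few}
If $W$ has multiplicity at most $n$, then almost every $\rho\in W$ has, for every $K$, only finitely many $K$--good pants decompositions.
\end{Proposition}

\begin{proof}
It is enough to treat one integer $K$ and the orbit of one pants decomposition $P$. Let $E$ be as in Lemma \ref{finite}. If $\phi^{-1}P$ is $K$--good for $\rho$, then $P$ is $K$--good for $\phi\rho$. For $\rho$ outside a null set, we can compose $\phi$ with Dehn twists about $P$ so that $\phi\rho\in E$, and this does not change $\phi^{-1}P$. So the number of $K$--good decompositions in the orbit of $P$ is at most $\#\{\phi\mid\phi\rho\in E\}$. By \eqref{unfold}, this is finite almost everywhere on $W$.
\end{proof}

\section{Recurrence and proof of Theorems \ref{A} and \ref{C}}\label{s:rec}

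We now show that the failure of (BQ2) produces infinitely many good pants decompositions, and then compare this with Proposition \ref{few}.

\subsection{Connectedness}

Let $\mathcal T$ be the Teichm\"uller space of hyperbolic structures on $\Sigma$ with geodesic boundary of arbitrary positive lengths.

\begin{Lemma}\label{conn}
For every representation $\rho$ and every $K_0$, there are a path-connected set $\Yc\subset\mathcal T$ and a constant $A>0$ such that:
\begin{enumerate}[(a)]
\item every $Y\in\Yc$ has boundary lengths at most $A$;
\item for every $L$ there is $K$ such that $|\Tr\rho(\gamma)|\le K$ whenever $\gamma\in\Sc$ and $\ell_Y(\gamma)\le L$ for some $Y\in\Yc$;
\item if $\gamma\in\Sc$ and $|\Tr\rho(\gamma)|\le K_0$, then $\ell_Y(\gamma)\le A$ for some $Y\in\Yc$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We construct a connected family of equivariant maps of bounded area, and uniformize the induced metrics.

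\vskip 3pt
\underline{\textit{Step 1}:} the maps.

Give $\Sigma$ a piecewise linear structure, and let $N_0$ be a closed collar of $\partial\Sigma$, empty if $\Sigma$ is closed. Choose a finite symmetric set $\Psi$ of piecewise linear homeomorphisms which are the identity on $N_0$ and generate a finite index subgroup of $\MCG$. Let $\mathcal H$ be the group of homeomorphisms that they generate. Choose representatives $\gamma_1,\dots,\gamma_q$ of the $\mathcal H$--orbits in $\Sc$, with closed regular neighborhoods $N_i$ disjoint from $N_0$. Fix a triangulation $T$ in which $N_0,\dots,N_q$ are subcomplexes. For each $\psi\in\Psi$, fix a subdivision $T_\psi$ of $T$ such that $\psi^{-1}$ maps each of its simplices affinely into a simplex of $T$.

View $\Hy^3$ as the projectivization of the convex cone $\mathcal P$ of positive definite Hermitian $2\times2$ matrices, on which $G$ acts linearly. Fix an equivariant map $F_*\colon\widetilde\Sigma\to\mathcal P$ which is affine on the simplices of $T$. For a triangulation $T'$, let $\Fc(T')$ be the convex set of equivariant maps $\widetilde\Sigma\to\mathcal P$ that are affine on the simplices of $T'$ and agree with $F_*$ over $N_0$. Here the simplices of $\phi T$ and $\phi T_\psi$, for $\phi\in\mathcal H$, carry the affine structures transported by $\phi$. Each $\Fc(\phi T)$ is non-empty, and
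\[\Fc(\phi T)\cup\Fc(\phi\psi T)\subset\Fc(\phi T_\psi).\]
So any $F\in\Fc(\phi T)$ is joined to $F_*$ by a path $F_t$ made of finitely many segments, each contained in some $\Fc(\phi'T_\psi)$. The projectivization $f_t\colon\widetilde\Sigma\to\Hy^3$ maps each triangle either injectively onto a geodesic triangle or into a geodesic. If $g$ is the metric of $\Hy^3$, then the area of $(\Sigma,f_t^*g)$ is therefore at most $\pi$ times the largest number of triangles in any $T_\psi$.

\vskip 3pt
\underline{\textit{Step 2}:} the metrics.

Let $m_0$ be the piecewise Euclidean metric in which the triangles of $T$ are equilateral. Fix a large constant $A_1$, depending only on $\rho$, $K_0$ and the choices above. Call a measurable Riemannian metric $m$ \emph{admissible} if it is bi-Lipschitz to $m_0$ and satisfies:
\begin{itemize}
\item $m\ge f^*g$ for some Lipschitz equivariant map $f$;
\item $m$ has area at most $A_1$;
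\item $m_0\le m\le A_1m_0$ on $N_0$.
\end{itemize}
By the measurable Riemann mapping theorem, applied to the orientation cover of the double, the conformal class of $m$ defines a point $Y(m)\in\mathcal T$. This point varies continuously with $m$ in the bi-Lipschitz topology.

Let $f_*$ be the projectivization of $F_*$. The metrics $f_*^*g+1_{N_0}m_0+\eta m_0$, for $0<\eta\le1$, form a path of admissible metrics. Let $\mathcal M$ be the path component of the admissible metrics that contains them, and put $\Yc=Y(\mathcal M)$. For each path $F_t$ of Step 1, and for $\eta$ small enough, the metrics
\begin{equation}\label{metric}
f_t^*g+1_{N_0}m_0+\eta m_0
\end{equation}
are admissible and vary continuously with $t$. So they belong to $\mathcal M$.

\vskip 3pt
\underline{\textit{Step 3}:} the three properties.

The core of an annulus of modulus $M$ in $Y(m)$ has hyperbolic length at most $\pi/M$. The components of $N_0$ have modulus bounded below, which gives (a).

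Suppose that $\ell_{Y(m)}(\gamma)\le L$. By the collar lemma, $\gamma$ or $\gamma^2$ is the core of an annulus of modulus at least some $M(L)>0$. The loops going once around this annulus have $m$--length at least $\ell_\rho(\gamma)$. The length--area inequality gives $M(L)\,\ell_\rho(\gamma)^2\le A_1$, which proves (b).

Finally, let $\gamma=\phi(\gamma_i)$, with $\phi\in\mathcal H$ and $|\Tr\rho(\gamma)|\le K_0$. Choose $o\in\mathcal P$ of determinant $1$ whose class in $\Hy^3$ is moved at most $\ell_\rho(\gamma)+1$ by $\rho(\gamma)$. Take a fixed set of representatives of the vertices of the universal cover of $N_i$ modulo the deck group, and transport it by $\phi$. Choose $F\in\Fc(\phi T)$ taking the value $o$ at these vertices. If we conjugate $o$ to the identity matrix, then $\rho(\gamma)$ lies in a compact subset of $G$ depending only on $K_0$. Hence $f^*g\le C\phi_*m_0$ on $\phi(N_i)$, with $C$ independent of $\gamma$.

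Start from the metric \eqref{metric} for $F$, with $\eta$ so small that $\eta m_0\le\phi_*m_0$. Add to it $\theta\,1_{\phi(N_i)}\phi_*m_0$, where $\theta$ increases from $0$ to $1$. The area of $\phi(N_i)$ stays uniformly bounded, so these metrics belong to $\mathcal M$. The last one is uniformly bi-Lipschitz to $\phi_*m_0$ on $\phi(N_i)$. So $\gamma$ or $\gamma^2$ is the core of an annulus of modulus bounded below, which proves (c).
\end{proof}

\subsection{Existence of good pants decompositions}

\begin{Proposition}\label{many}
Suppose that $\rho$ does not satisfy {\rm(BQ2)}, and that no $1$--sided curve has trace zero. Then, for some $K$, infinitely many pants decompositions are $K$--good for $\rho$.
\end{Proposition}

\begin{proof}
Choose $K_0\ge1$ such that infinitely many curves of $\Sc_2$ have trace of modulus at most $K_0$. Let $\Yc$ and $A$ be given by Lemma \ref{conn}, and let $L$ be the constant of Bers' theorem for $A$.

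\vskip 3pt
\underline{\textit{Case 1}:} $|\Tr\rho(\alpha)|$ is bounded away from zero on $\Sc_1$, or $\Sc_1$ is empty.

By (a), (c) and Bers' theorem, each of our infinitely many curves belongs to a pants decomposition of length at most $L$ on some $Y\in\Yc$. By (b), these decompositions have uniformly bounded traces. For large $K$ they also satisfy (i), so they are $K$--good.

\vskip 3pt
\underline{\textit{Case 2}:} $\inf_{\Sc_1}|\Tr\rho(\alpha)|=0$.

Fix $Y^0\in\Yc$. Only finitely many curves have length at most $A$ on $Y^0$. Let $\varepsilon\in(0,1)$ be smaller than the modulus of the trace of each $1$--sided curve among them. By (c), there is a path $(Y^t)_{0\le t\le1}$ in $\Yc$ such that some $1$--sided curve with $|\Tr\rho|<\varepsilon$ has length at most $A$ on $Y^1$.

Let $\mathcal A$ be the set of $1$--sided curves having length at most $A$ on some $Y^t$. It is finite, since the path is compact. Choose $\beta\in\mathcal A$ minimizing $|\Tr\rho|$. Then $|\Tr\rho(\beta)|<\varepsilon$, and so $\ell_{Y^0}(\beta)>A$. By continuity, $\ell_Y(\beta)=A$ for some $Y=Y^t$. Extend $\beta$ to a pants decomposition $P$ of length at most $L$ on $Y$.

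Let $\alpha\in P$ be a $1$--sided curve minimizing $|\Tr\rho|$, where we take $\alpha=\beta$ if possible. If $\alpha\ne\beta$, then $\alpha\notin\mathcal A$. In either case $\ell_Y(\alpha)\ge A$. All cuffs have length at most $2L$, so \eqref{dual2} bounds $\ell_Y(\alpha^*)$ in terms of $A$ and $L$. By (b), the traces of $\alpha^*$ and of the curves of $P$ are bounded independently of $\varepsilon$. By \eqref{dual}, condition (ii) holds. So $P$ is $K$--good, with $K$ independent of $\varepsilon$.

The decomposition $P$ contains a curve with $0<|\Tr\rho|<\varepsilon$. Letting $\varepsilon\to0$, we obtain infinitely many distinct ones.
\end{proof}

\subsection{Conservativity}

\begin{proof}[Proof of Theorem \ref{C}]
Let $W_n$ be the set of $\rho\in W$ such that $\phi\rho\in W$ for at most $n$ elements $\phi$. It has multiplicity at most $n$, and we must show that it is null.

Suppose that $V$ is not exceptional. Almost every $\rho\in W_n$ sends all the curves of $\Sc$ to loxodromic elements. Such a $\rho$ satisfies (BQ1) and is not in $\X_Q$, so it fails (BQ2). Moreover, none of its $1$--sided curves has trace zero. By Proposition \ref{many}, it has infinitely many $K$--good pants decompositions for some $K$. By Proposition \ref{few}, the points of $W_n$ with this property form a null set. So $W_n$ is null.

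The exceptional variety is the quotient of $\mathrm{Hom}(\Z^2,\C^*)$ by inversion, and Haar measure gives an invariant measure $\nu$ on it. For almost every $\xi\colon\Z^2\to\C^*$, the linear form $\log|\xi|$ has irrational slope. Continued fractions then give infinitely many bases of $\Z^2$ on which this form takes values in $[-1,1]$. So almost every orbit visits a fixed compact set $E$ infinitely often, and \eqref{unfold} shows that $W_n$ is null.
\end{proof}

\subsection{Maximality}

\begin{proof}[Proof of Theorem \ref{A}]
The first sentence is Proposition \ref{open}. Let $U\subset V$ be an open neighborhood of $\rho_0$, and suppose that each $\rho\in U$ satisfies $\phi\rho\in U$ for only finitely many $\phi$. We show that $\rho_0\in\X_Q$.

By Theorem \ref{C}, almost every point of $U$ is in $\X_Q$. The exceptional variety is disjoint from $\X_Q$ by Lemma \ref{irr}, so $V$ is not exceptional.

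We claim that (BQ1) holds everywhere on $U$. The trace of $\gamma\in\Sc_2$ is a non-constant regular function on the irreducible variety $V$, and hence is an open map. If it took a value in $[-2,2]$ on $U$, it would also take a value $2\cos(\pi r)$ with $r\in(0,1)$ rational. At such a point $\rho(\gamma)$ has finite order, so a non-trivial power of the Dehn twist about $\gamma$ fixes $\rho$. This twist has infinite order, which contradicts the assumption on $U$ and proves the claim.

Let $\varpi\colon\widehat V\to V$ be a resolution of singularities. Choose a coordinate ball $\mathbb B\subset\varpi^{-1}(U)$ centered at a preimage of $\rho_0$. Since $\varpi$ is birational, $\varpi(\mathbb B)$ has positive measure, and so contains some $\rho_1\in\X_Q$. By the claim, the functions $\rho\mapsto\ell_\rho(\gamma)$, for $\gamma\in\Sc_2$, pull back to positive harmonic functions on $\mathbb B$. Harnack's inequality gives a constant $k>0$, independent of $\gamma$, such that
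\[\ell_{\rho_0}(\gamma)\ge k\,\ell_{\rho_1}(\gamma)\qquad\text{for all }\gamma\in\Sc_2.\]
Hence $\rho_0$ satisfies (BQ1) and (BQ2).

For the last sentence of the theorem, let $\Lambda<\MCG$ have finite index. Suppose that $\phi\rho\in U$ for infinitely many $\phi$. Infinitely many of these $\phi$ lie in one coset $\Lambda\phi_0$, so $\lambda U$ meets $U$ for infinitely many $\lambda\in\Lambda$. Thus a point outside $\X_Q$ cannot belong to an open set on which $\Lambda$ acts properly discontinuously.
\end{proof}

\section{Concluding Remarks}

\subsection{The remaining surfaces}
Four surfaces of negative Euler characteristic are not covered. The pair of pants and the two-holed projective plane have finite mapping class groups, and that of the one-holed Klein bottle is virtually cyclic. In the closed non-orientable surface of genus three, all the curves of $\Sc_2$ lie in an invariant one-holed torus.

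\subsection{Quasi-Fuchsian characters}
Bowditch \cite{Bow} conjectured that, for the once-punctured torus with boundary trace $-2$, the set $\X_Q$ consists of the quasi-Fuchsian characters. We do not prove this. By Theorem \ref{A}, his conjecture and its analogue for closed orientable surfaces are equivalent to the statement that every domain of discontinuity consists of quasi-Fuchsian characters.

\subsection{Ergodicity and free groups}
Theorem \ref{C} leaves open whether the action on $V\setminus\X_Q$ is ergodic. Minsky's question for $\Out(F_n)$ with $n\ge3$ also remains open. Theorem \ref{A} shows that every domain of discontinuity for $\Out(F_n)$, and in particular $\X_{\mathrm{ps}}$, is contained in the Bowditch set of every marked surface with fundamental group $F_n$.

\appendix

\section{Explicit expression of the invariant measure}\label{app}

In this appendix we prove Proposition \ref{vol}. The measure is Witten's torsion volume \cite{Wit}; see Heusener--Porti \cite{HP} for its holomorphic version, and Norbury \cite{Nor} for the corresponding formula on non-orientable Teichm\"uller spaces. Put $b'=b$ if $V=\X_\omega$, and $b'=0$ if $V=\X$. Then $d=e+s+b-b'$.

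\subsection{Gluing data}

Let $R_P$ be the variety of the following data:
\begin{itemize}
\item for each pair of pants, three cuff matrices in $G$ with product $I$;
\item for each $2$--sided $c\in P$, a matrix $T_c\in G$ conjugating one of its cuff matrices to the other, or to the inverse of the other, as dictated by the gluing;
\item for each $1$--sided $\alpha\in P$, a matrix $S_\alpha\in G$ whose square is its cuff matrix.
\end{itemize}
In the relative case we also prescribe the boundary traces. There is a surjection $R_P\to V$. The variety $R_P$ is locally defined by $3e+3s+b'$ equations in $G^{2p+e+s}$. So each of its components has dimension at least $6p-b'=3p+e+d$.

We now bound the dimension of the fibers of $R_P\to\C^d$. A pair of pants has $j=0$, $1$ or $3$ central cuff matrices. For given traces and given $j$, its matrices vary in a set of dimension at most $3-j$. The matrix $T_c$ varies in dimension at most $1$, unless both of its cuffs are central, when it varies in dimension $3$. The identity $a_\alpha S_\alpha=S_\alpha^2+I$ determines $S_\alpha$ when $a_\alpha\neq0$. When $a_\alpha=0$, the cuff is $-I$ and $S_\alpha$ varies in dimension $2$. Adding up, the fiber over a point where exactly $k$ of the $a_\alpha$ vanish has dimension at most $3p+e+k$.

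A pair of pants with cuff traces $x,y,z$ is reducible exactly when
\[x^2+y^2+z^2-xyz-4=0.\]
If $\chi(\Sigma)\le-2$, then by \eqref{adj} this equation is monic in one of the coordinates $x_c$. So it is non-trivial on each subspace defined by the vanishing of some of the $a_\alpha$. For the one-holed torus, with boundary trace $z$, it reads $(z-2)(z+2-x^2)=0$, which is non-trivial because $V$ is not exceptional. The equations $x_c=\pm2$ are also non-trivial on these subspaces. It follows that the preimage of $V\setminus V_P$ in $R_P$ has dimension at most
\[\max_k\ \big((3p+e+k)+(d-k-1)\big)<3p+e+d.\]
So it contains no component of $R_P$, and $V_P$ is dense.

On $V_P$ no cuff is central, so all the $a_\alpha$ are non-zero. Each pair of pants is determined up to conjugacy by its traces, and these can be prescribed freely in a Zariski open subset of $\C^d$. The only remaining choice is that of $T_c$, in a coset of the centralizer $\C^*$ of its cuff. This gives the coordinate $z_c$, which is defined up to the finite group of central changes of basis in the pairs of pants. A Dehn twist multiplies $T_c$ by the cuff matrix or its inverse. So $V_P$ is a connected manifold, $V$ is irreducible, and (1) and (2) hold.

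\subsection{The volume form}

Let $dg$ be a bi-invariant holomorphic volume form on $G$. Embed a graph in $\Sigma$ so that its complementary regions are discs and boundary collars, and assign an element of $G$ to each edge. Impose the constraints that the holonomy around each disc is $I$ and, in the relative case, that the holonomy around each collar has the prescribed trace.

Suppose that the constraints are a submersion at an irreducible representation. Take the product of the forms $dg$ over the edges. Divide it by the pull-back, under the constraints, of one copy of $dg$ for each disc and one form $d\omega_i$ for each prescribed trace. Then divide by the volume form of the gauge group, which is one copy of $dg$ for each vertex. This defines a holomorphic volume form $\Omega$, up to sign, on an open subset of $V$.

Subdividing an edge adds one edge variable and one gauge variable. Splitting a region by a new edge adds one edge variable and one constraint that determines it. By invariance of $dg$, neither move changes $\pm\Omega$ or its domain. Any two graphs are related by such moves, their inverses and isotopy. So the measure $\nu=|\Omega|^2$, extended by zero, does not depend on the graph, and is therefore $\MCG$--invariant.

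\subsection{Computation on $V_P$}

Choose the graph with one vertex in each pair of pants, one loop for each cuff, and one edge for each $T_c$ and each $S_\alpha$. Its space of solutions is $R_P$. We compute three kinds of factors, up to non-zero constants.

\emph{Pairs of pants.} After eliminating one cuff, the variables are a pair in $G^2$. On the set of non-commuting pairs, conjugation is locally free and the three traces $(x,y,z)$ form a submersion. So the ratio of $dg\wedge dg$ to the product of $dx\wedge dy\wedge dz$ with the gauge volume is a regular function without zeros on this set. The commuting pairs have codimension $2$, so this function extends to a unit on $G^2$, and such units are constant. Each pair of pants thus contributes $dx\wedge dy\wedge dz$; compare \cite{HP}.

\emph{$2$--sided curves.} Let the two cuffs have traces $x=\mu+\mu^{-1}$ and $x'=\mu'+\mu'^{-1}$. The form $dg$ in the variable $T_c$ is the product of $dz_c/z_c$ with the invariant form on $G/\C^*$. By Weyl's integration formula, the constraint pulls $dg$ back to the product of this invariant form with $(\mu-\mu^{-1})^2\,d\log(\mu/\mu')$. On the other hand, where $\mu=\mu'$,
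\[dx\wedge dx'=(\mu-\mu^{-1})^2\,d\log\mu\wedge d\log\mu'.\]
The quotient is
\[\frac{d\mu}{\mu}\wedge\frac{dz_c}{z_c}=\frac{dx_c}{\sqrt{x_c^2-4}}\wedge\frac{dz_c}{z_c}.\]

\emph{$1$--sided curves.} The map $S\mapsto S^2$ has Jacobian $\det(1+\mathrm{Ad}\,S)=2(\Tr S)^2$. The cuff has trace $a_\alpha^2-2$, so the contribution is
\[\frac{d(a_\alpha^2-2)}{2a_\alpha^2}=\frac{da_\alpha}{a_\alpha}.\]

Each boundary cuff contributes $d\omega_i$, which is divided out in the relative case. These computations also show that the constraints are a submersion over $V_P$. Multiplying the factors gives (3), and completes the proof of Proposition \ref{vol}.

\end{document}
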